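\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb,amsmath,amsfonts,enumitem,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{result}[theorem]{Result}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ov}{\overline}
\newcommand{\avol}{\widehat{\operatorname{vol}}}
\newcommand{\vol}{\operatorname{vol}}
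\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Algebraic units in several variables]{Limit distributions of the conjugates of algebraic units in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be any compact subset of $(\C^*)^d$. We determine all limit distributions of generic Galois
orbits of small height relative to $K$, and we show that each of them is attained by points whose
coordinates are algebraic units. This contains the equidistribution theorem of Levenberg and Londhe,
which treats $d=1$ and Cantor capacity one. Such a description of the limit distributions of integral
points was known only on curves. The proof restricts an arithmetic Fujita approximation to a
curve and controls the cost of removing denominators by an auxiliary polynomial.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

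This article concerns the distribution of the Galois conjugates of points of $(\C^*)^d$ whose
coordinates are algebraic units. We call these \emph{unit points}. Bilu \cite{Bi} proved that the
conjugates of a generic sequence of points of small Weil height equidistribute on the unit torus. For $d=1$,
Rumely \cite{Ru} replaced the circle by a compact set of logarithmic capacity one. Levenberg and Londhe
\cite[Theorem~1.1]{LL} then considered compact sets $K\subset\C^*$ whose Cantor capacity \cite{Ca} with
respect to $0$ and $\infty$ is one. They showed that the zeros of squarefree integer polynomials of growing
degree and small height relative to $K$ equidistribute with respect to an explicit measure $\nu_K$.
Here we drop the restrictions on both the capacity and the dimension.
\smallskip

Fix embeddings of $\ov\Q$ into $\C$ and into each $\ov\Q_p$. For a nonempty finite Galois-stable set
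$Z\subset\ov\Q^d$, let $\delta_Z$ be the uniform probability measure on $Z$. When $Z$ is the orbit of a
point $x$, we write $x$ in place of $Z$. A sequence $\{Z_n\}$ is \emph{generic} if
$\delta_{Z_n}(\{f=0\})\to0$ for every nonzero $f\in\Z[z_1,\dots,z_d]$. For orbits this is the usual
notion, and for $d=1$ it means $\#Z_n\to\infty$.

Let $K\subset(\C^*)^d$ be compact and nonempty, and let $\rho_K$ be the distance to $K$ in the flat metric
$\sum|dz_i/z_i|^2$. The \emph{height of $Z\subset(\ov\Q^*)^d$ relative to $K$} is
\[
h_K(Z):=\frac1{\#Z}\sum_{x\in Z}\Big(\rho_K(x)+\sum_p\sum_{i=1}^d\big|\log|x_i|_p\big|\Big).
\]
The sum over primes vanishes exactly when $Z$ consists of unit points. Let $\cA(K)$ be the set of
probability measures $\mu$ on $K$ that are invariant under complex conjugation and satisfy
\begin{equation}\label{E:smyth}
\int\log|f|\,d\mu\ge0\quad\text{for all nonzero } f\in\Z[z_1^{\pm1},\dots,z_d^{\pm1}].
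\end{equation}

\begin{theorem}\label{T:units}
Let $d\ge1$ and let $K\subset(\C^*)^d$ be a nonempty compact set. For a probability measure $\mu$ on
$(\C^*)^d$ the following are equivalent.
\begin{enumerate}[label=\textup{(\alph*)}]
\item There is a generic sequence $\{Z_n\}$ with $h_K(Z_n)\to0$ and $\delta_{Z_n}\to\mu$ weak*.
\item There is a generic sequence of unit points $\{x_n\}$ with $h_K(x_n)\to0$ and
$\delta_{x_n}\to\mu$ weak*.
\item $\mu\in\cA(K)$.
\end{enumerate}
In particular, all generic sequences with $h_K\to0$ equidistribute with respect to a given measure $\nu$
if and only if those consisting of unit points do, and this happens if and only if $\cA(K)\subset\{\nu\}$.
\end{theorem}

\noindent Weak* convergence is tested on bounded continuous functions. We deduce the theorem of
Levenberg and Londhe from Theorem~\ref{T:units} in Section~\ref{SS:LL}.
\smallskip

In dimension one, much more than equidistribution is known. Smith \cite{Sm} and Orloski--Sardari
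\cite{OS} proved that inequalities like \eqref{E:smyth} characterize the compactly supported limit measures of
algebraic integers. Burgos Gil, Menares, Qu and Sombra \cite[Theorem~B]{BMQS} treated measures with a finite
logarithmic moment. Qu and Yang \cite{QY} recently extended these results to integral points on arbitrary
curves, which includes algebraic units. In higher dimension, Szachniewicz \cite[Theorem~A]{Sz} produces
algebraic points with approximately prescribed heights, and the equivalence of (a) and (c) should be regarded as a
consequence of his work. His points have small denominators but need not be integral. The integral version
of his theorem in \cite{QY} is for curves. Autissier \cite{Au} constructs integral points of bounded height
in any dimension, without prescribing their distribution. The new assertion in
Theorem~\ref{T:units} is therefore the implication (c)$\Rightarrow$(b) for $d\ge2$.

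One refinement from dimension one is not obtained here. In \cite{Sm,OS,QY}, \emph{all} conjugates can be kept
in a given neighborhood of $K$. As in \cite{LL}, our condition $h_K\to0$ lets a vanishing proportion of them
lie outside it. We do not know whether this can be avoided for $d\ge2$.

\medskip
\noindent\textbf{A Fekete--Szeg\H{o} theorem in several variables:}
Theorem~\ref{T:units} shows that small integer polynomials are the only obstruction to the existence of unit points of
small height.

\begin{corollary}\label{C:FS}
Let $K\subset(\C^*)^d$ be nonempty and compact, and let $\psi:K\to\R$ be continuous. Assume that both are invariant under
complex conjugation. Then exactly one of the following holds.
\begin{enumerate}
\item There are an integer $m\ge1$ and a nonzero $f\in\Z[z_1^{\pm1},\dots,z_d^{\pm1}]$ with $|f|<e^{m\psi}$ on $K$.
\item There is a generic sequence of unit points with $h_K\to0$ whose conjugates equidistribute with respect
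to a measure $\mu$ with $\int\psi\,d\mu\le0$.
\end{enumerate}
\end{corollary}

\noindent The case $\psi=0$ is a theorem of Fekete--Szeg\H{o} type. For general $\psi$, the corollary says that
Smyth's method of auxiliary functions gives the optimal bound for unit points in every dimension.
\smallskip

We obtain Theorem~\ref{T:units} from a result that allows other denominators and noncompact supports.
Let $Q\in\Z[z_1,\dots,z_d]$ have degree $q\ge0$ and coprime coefficients. Put
\[
R:=\Z[z_1,\dots,z_d][1/Q],\qquad \cU:=\operatorname{Spec}R.
\]
Thus $\cU(\ov\Z)$ consists of the $d$-tuples $x$ of algebraic integers such that $Q(x)$ is a unit. On $\cU(\C)$
define
\[
g(z):=\log\frac{c\,(1+\Vert z\Vert^2)^{(q+1)/2}}{|Q(z)|},
\]
where the constant $c\ge e$ is large enough that $g\ge1$.

\begin{theorem}\label{T:integral}
Let $\mu$ be a probability measure on $\cU(\C)$, invariant under complex conjugation, with
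$\int g\,d\mu<\infty$. The following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\int\log|f|\,d\mu\ge0$ for all nonzero $f\in R$.
\item There is a generic sequence $x_n\in\cU(\ov\Z)$ with $\delta_{x_n}\to\mu$ weak* and
$\int g\,d\delta_{x_n}\to\int g\,d\mu$.
\end{enumerate}
\end{theorem}

The choice $Q=1$ gives algebraic integers, and for $d=1$ this is \cite[Theorem~B]{BMQS}. The choice
$Q=z_1\cdots z_d$ gives unit points.
\smallskip

The proof runs as follows. By nearly maximizing an arithmetic volume, we find an ample hermitian line
bundle on a blow-up of $\PP^d_\Z$ whose intersection numbers imitate $\mu$. This step follows Szachniewicz
\cite{Sz}, who adapted an argument of Ben Yaacov and Hrushovski; see also \cite{Ik}. We then restrict the
line bundle to a complete intersection curve. A section of it has non-integral zeros as soon as the bundle has
positive degree on a vertical curve lying over the boundary of $\cU$. This degree can be made a small
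fraction of the total, and it can be removed by adding a vertical divisor $W$. The difficulty is that
$W$ might still be large, because the special fibers of the curve may be poorly connected. Our main new step,
Lemma~\ref{L:key}, rules this out: the non-integral points of a hyperplane section are so few that they lie on a
hypersurface of small degree, and intersecting with that hypersurface bounds $W$.

\medskip
\noindent\textbf{Outline of the paper:}
Section~\ref{S:prelim} collects the facts we need about hermitian line bundles. The line bundle adapted to
$\mu$ is built in Section~\ref{S:ample} and the curve in Section~\ref{S:curve}.
Theorem~\ref{T:integral} is proved in Section~\ref{S:integral}. Section~\ref{S:units} contains the proofs
of Theorem~\ref{T:units} and its consequences.

\section{Hermitian line bundles}\label{S:prelim}

An \emph{arithmetic variety} is a normal integral scheme $\cX$, flat and projective over $\Z$, with smooth
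generic fiber $X$. Let $d=\dim X$. Hermitian metrics are smooth and invariant under complex conjugation.
We write line bundles additively, allow rational coefficients, and usually omit pull-backs from the notation. For a
smooth invariant function $\psi$, let $\ov\cO(\psi)$ be the trivial bundle with $\Vert1\Vert=e^{-\psi}$.
We write $L^d$ for the degree of $L$ on $X$, and $h_{\ov L}$ for the height attached to $\ov L$.
Arithmetic intersection numbers are normalized so that, for a nonzero section $s$ of $L_0$,
\begin{equation}\label{E:induction}
(\ov L_1\cdots\ov L_d\,|\dv s)=\ov L_0\cdots\ov L_d+\int_{\cX(\C)}\log\Vert s\Vert\,c_1(\ov L_1)\cdots c_1(\ov L_d).
\end{equation}

A section is \emph{small} if its sup norm is less than $1$. We call $\ov L$ \emph{nef} if $L$ is relatively nef,
$c_1(\ov L)\ge0$ and $h_{\ov L}\ge0$. We call it \emph{ample} if $L$ is relatively ample, $c_1(\ov L)>0$, and some
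multiple has small sections with no common zero on $X$. We write $\ov L\le\ov M$ if some positive multiple of
$\ov M-\ov L$ has a nonzero section of sup norm at most $1$. The arithmetic volume $\avol$ is invariant under
birational pull-back and increasing for $\le$. Intersection numbers of nef bundles are nonnegative and
increasing for $\le$, and $\avol(\ov L)=\ov L^{d+1}$ for nef $\ov L$. See \cite{Zh,Yu1,Mo}.

\begin{result}[{\cite[Theorem~2.2]{Yu1}}]\label{R:siu}
If $\ov L$ and $\ov M$ are nef, then $\avol(\ov L-\ov M)\ge\ov L^{d+1}-(d+1)\,\ov L^d\cdot\ov M$.
\end{result}

\noindent Yuan states this for ample bundles. The nef case follows by continuity of the volume \cite{Mo}.

\begin{result}[{\cite[Theorem~C]{Yu2}, \cite{Ch}}]\label{R:fujita}
If $\avol(\ov D)>0$ and $\eta>0$, there are a birational morphism $\pi$ from an arithmetic variety to
$\cX$ and an ample $\Q$-line bundle $\ov A\le\pi^*\ov D$ with $\ov A^{d+1}>\avol(\ov D)-\eta$.
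\end{result}

\noindent To match our conventions, pull the bundle of \cite{Yu2} back to a normal, generically smooth model.
There it is nef and big, so it dominates an ample bundle. A convex combination of the two, with small weight on
the ample one, has the stated properties.

\begin{result}[{\cite[Theorem~1.2]{Wi}}]\label{R:semiample}
On a regular arithmetic surface, a relatively nef line bundle of positive degree on the generic fiber has a globally
generated multiple.
\end{result}

\noindent Indeed, Witaszek's theorem reduces this to the union of the vertical curves of degree zero. On that
projective curve over finite fields the bundle is numerically trivial, hence torsion.

\begin{result}[{\cite{Ti,Bo}, \cite[\S2]{Zh}}]\label{R:bergman}
Let $\ov L$ have positive curvature on a compact complex manifold of dimension $d$.
\begin{enumerate}
\item For an $L^2$-orthonormal basis $\{u_i\}$ of $H^0(nL)$, the function $n^{-d}\sum\Vert u_i\Vert^2$ converges
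uniformly to a positive continuous function as $n\to\infty$.
\item Fix a finite set. For large $n$, any values of norm at most $1$ on this set are taken by a section of $nL$
of sup norm at most $e^{o(n)}$.
\end{enumerate}
\end{result}

\begin{lemma}\label{L:basis}
Suppose that $L$ is ample on $X$ and that $\ov L$ has small sections with no common zero on $X$. Let $I$ be an
ideal sheaf on $\cX$. Then there is $\theta<1$ such that every lattice in $H^0(X,nL\otimes I)$ containing
$H^0(\cX,nL\otimes I)$ has a basis of sections of sup norm $O(\theta^n)$.
\end{lemma}

\begin{proof}
Finitely many of the small sections define a finite morphism from $X$ to a projective space. Hence
$\bigoplus_nH^0(X,nL\otimes I)$ is a finitely generated module over the $\Q$-algebra they generate. Choose
integral homogeneous generators and multiply them by monomials in the small sections. This gives a spanning
set of exponentially small integral sections. Finally, a lattice of rank $r$ with $r$ independent vectors of
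norm at most $a$ has a basis of vectors of norm at most $ra$.
\end{proof}

\section{An ample line bundle adapted to the measure}\label{S:ample}

In this section and the next, $\mu$ satisfies condition (i) of Theorem~\ref{T:integral}.
Let $B\subset\PP^d_\Z$ be the sum of the hyperplane at infinity and the divisor of the homogenization of $Q$. Its
complement is $\cU$, and it has no vertical component. Let $\ov B$ be $\cO(B)$ with $\Vert1\Vert=e^{-g}$. This is
$\cO(q+1)$ with the Fubini--Study metric divided by $c$, so $\ov B$ is ample and $h_{\ov B}\ge1$. For
$x\in\cU(\ov\Z)$ we have $h_{\ov B}(x)=\int g\,d\delta_x$.

Fix $\eps>0$, a hypersurface $Y\subset\PP^d_\Q$ containing $B_\Q$, and smooth conjugation-invariant functions
$\psi_1,\dots,\psi_m$ on $\PP^d(\C)$. Put $g_\mu:=\int g\,d\mu$ and
\[
\ov G_0:=\ov B-\ov\cO(g_\mu+\eps),\qquad
\ov G_i:=\ov\cO\Big(\psi_i-\int\psi_i\,d\mu-\eps\Big)\quad(1\le i\le m).
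\]
Our aim is to find
\begin{equation}\label{E:goal}
x\in\cU(\ov\Z)\setminus Y\quad\text{with}\quad h_{\ov G_i}(x)\le3\eps\quad(0\le i\le m).
\end{equation}

\subsection{Maximizing a volume}

\begin{lemma}\label{L:volume}
There are a hermitian line bundle $\ov D$ on $\PP^d_\Z$ with $D$ a positive multiple of $B$, a birational
morphism $\pi:\cX\to\PP^d_\Z$ from an arithmetic variety, and an ample $\ov L\le\pi^*\ov D$ with the following
property. If $\ov L'$ is nef on a birational model above $\cX$ and $\ov L\le\ov L'\le\ov D$, then
\[
\ov L'^{\,d}\cdot\ov G_i\le\eps L^d\quad(0\le i\le m).
\]
\end{lemma}

\begin{proof}
The property is unchanged when $\ov D$ and $\ov L$ are multiplied by the same integer, so we may use rational
coefficients. Let $a>0$. A nonzero section of $n(a\ov B+\ov\cO(\psi))$ of sup norm at most $1$ is an element $f\in R$
with $\log|f|\le n(ag+\psi)$. By (i), it can exist only if $\int(ag+\psi)\,d\mu\ge0$.

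For $t\in\Q_{\ge0}^{m+1}$ put $\ov D_t:=\ov B+\sum t_i\ov G_i$. The corresponding integral is
$g_\mu-\eps\sum t_i$. Hence
\[
\avol(\ov D_t)=0\ \text{ if }\ \sum t_i>g_\mu/\eps,\qquad
\avol\big(\ov D_t-\ov\cO(g_\mu+1)\big)=0\ \text{ for all }t.
\]
Choose a multiple $\ov\Omega$ of $\ov B$ so large that each $\ov\Omega+\ov G_i$ is nef, $\ov G_i\le\ov\Omega$, and
$\ov D_t\le\ov\Omega$ whenever $\sum t_i\le g_\mu/\eps$. Then $v:=\sup_t\avol(\ov D_t)$ is positive and finite.

Let $\tau\in(0,1)$ be rational with $\tau^2<v/2$. By Result~\ref{R:fujita} there are $\ov D=\ov D_t$ and an ample
$\ov L\le\ov D$ with $\ov L^{d+1}>v-\tau^2$. Let $\ov L'$ be as in the statement. Apply Result~\ref{R:siu} to
\[
\ov L'+\tau\ov G_i=\big(\ov L'+\tau(\ov\Omega+\ov G_i)\big)-\tau\ov\Omega
\]
and expand in $\tau$, using $\ov L'\le\ov\Omega$ and $\ov\Omega+\ov G_i\le2\ov\Omega$. With
$c_1:=(d+1)3^d\,\ov\Omega^{d+1}$ we get
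\[
v\ge\avol(\ov D_t+\tau\ov G_i)\ge\avol(\ov L'+\tau\ov G_i)
\ge v-\tau^2+(d+1)\tau\,\ov L'^{\,d}\cdot\ov G_i-c_1\tau^2.
\]
Thus $\ov L'^{\,d}\cdot\ov G_i\le(c_1+1)\tau$. Result~\ref{R:siu} also gives
\[
0=\avol\big(\ov L-\ov\cO(g_\mu+1)\big)\ge v/2-(d+1)(g_\mu+1)L^d.
\]
So $L^d$ has a positive lower bound independent of $\tau$, and it suffices to take $\tau$ small.
\end{proof}

After passing to a multiple, $\ov D-\ov L$ has a nonzero section $u$ of sup norm at most $1$. Let $S$ be a nonempty
finite set of primes, containing those that lie below a vertical component of $\dv u$ or a vertical
$\pi$-exceptional divisor. Put $m_S:=\prod_{p\in S}p$. Passing to a further multiple does not affect $S$, so we may
assume that $L$ is very ample and has small sections with no common zero on $X$. By graded prime avoidance, we may
also assume that
\begin{equation}\label{E:noether}
\text{there are $y_0,\dots,y_d\in H^0(\cX,L)$ with no common zero above $S$.}
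\end{equation}
All these data are now fixed. In Sections~\ref{S:ample} and~\ref{S:curve}, implied constants may depend on them,
but not on the integer $k$ introduced next or on the curve.

\subsection{Changing the model above $S$}\label{SS:models}
Multiplication by $u^k$ embeds $H^0(X,kL)$ in $R\otimes\Q$. Put
\[
\Lambda_k:=H^0(X,kL)\cap R.
\]
As $B$ has no vertical component, $\Lambda_k$ consists of those $s$ for which $su^k$ is a regular section of $kD$.
The poles of such an $s$ on $\cX$ are bounded by $k$ times the vertical part of $\dv u$. Hence there is an integer
$c_0\ge1$, independent of $k$, such that
\[
H^0(\cX,kL)\subset\Lambda_k\subset m_S^{-c_0k}H^0(\cX,kL).
\]
Let $\cX_k\to\cX$ be the normalized blow-up of the base ideal of $m_S^{c_0k}\Lambda_k$. It is an isomorphism away from
the fibers above $S$. On $\cX_k$ the lattice $\Lambda_k$ generates a line bundle $kL_k$, where
\begin{equation}\label{E:Ek}
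L_k=L+E_k,\qquad0\le E_k\le c_0\dv(m_S),
\end{equation}
and $E_k$ is a vertical $\Q$-Cartier divisor. With the metric of $\ov L$, the bundle $\ov L_k$ is nef and
$\ov L\le\ov L_k\le\ov D$. Lemma~\ref{L:volume} gives
\begin{equation}\label{E:ambient}
\ov L_k^d\cdot\ov G_i\le\eps L^d\quad(0\le i\le m).
\end{equation}

For $p\in S$, let $V_p\subset\cX_k$ be the strict transform of $\PP^d_{\F_p}$. The next lemma shows that $V_p$
carries almost all of the degree of the fiber. Its proof is the convex body argument of \cite{KK,LM}.

\begin{lemma}\label{L:mass}
For each $p\in S$ we have $L_k^d\cdot V_p\to L^d$ as $k\to\infty$ through the factorials.
\end{lemma}

\begin{proof}
Clearly $L_k^d\cdot V_p\le L^d$. By the definition of $\Lambda_k$, the space $\Lambda_k/p\Lambda_k$ embeds in
$R/pR\subset\F_p(z_1,\dots,z_d)$, and it is the linear system cut out by $\Lambda_k$ on $V_p$. Extend the
lexicographic leading exponent of a polynomial to a homomorphism $\F_p(z_1,\dots,z_d)^*\to\Z^d$. Let $\Sigma_k$ be
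its set of values on the nonzero elements of $\Lambda_k/p\Lambda_k$. Then
\[
\#\Sigma_k=h^0(X,kL),\qquad\Sigma_k+\Sigma_l\subset\Sigma_{k+l},
\]
and the sets $\Sigma_k/k$ are uniformly bounded.

For large $k$, the bundle $kL-\pi^*\cO(1)$ has a nonzero section on $X$. So there is
$s\in\Lambda_k\setminus p\Lambda_k$ with $z_is\in\Lambda_k$ for all $i$, and the differences of elements of $\Sigma_k$
generate $\Z^d$. Let $\Pi_k$ be the convex hull of $\Sigma_k/k$. By Khovanskii's theorem \cite{Kh}, the $j$-fold sumset
of $\Sigma_k$ has $(1+o(1))(jk)^d\vol\Pi_k$ elements as $j\to\infty$. This number is at most $h^0(V_p,jkL_k)$. Asymptotic
Riemann--Roch for the nef bundle $L_k$ now gives $L_k^d\cdot V_p\ge d!\vol\Pi_k$.

Along the factorials, $\Pi_k$ increases to a bounded convex set $\Pi$ that contains $\Sigma_k/k$ for every $k$. Counting
lattice points in $k\Pi$ gives $\vol\Pi\ge\lim\#\Sigma_k/k^d=L^d/d!$.
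\end{proof}

\begin{lemma}\label{L:generators}
For large $k$, the lattice $\Lambda_k$ has generators $b_1,\dots,b_r$ with $r=O(k^d)$ such that
$\log\max_i\Vert b_i\Vert=O(\log k)$ uniformly on $X(\C)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{L:basis}, $\Lambda_k$ has a basis of exponentially small sections. Hence every element of
$\Lambda_k\otimes\R$ is exponentially close to $\Lambda_k$ in sup norm. Replace each member of an $L^2$-orthonormal
basis of $\Lambda_k\otimes\R$ by such a nearby lattice point, and adjoin the small basis. The upper and lower
bounds follow from Result~\ref{R:bergman}(1).
\end{proof}

\section{Passing to a curve}\label{S:curve}

This section is devoted to the following statement.

\begin{proposition}\label{P:curve}
There are a number field $F$, a regular projective arithmetic surface $\cC$ over $O_F$ with geometrically connected
generic fiber $C$, a morphism $\gamma:\cC\to\PP^d_\Z$ with $\gamma(C)\not\subset Y$, and a hermitian $\Q$-line bundle
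$\ov P$ on $\cC$ such that:
\begin{enumerate}[label=\textup{(P\arabic*)}]
\item $P$ is relatively nef and has degree zero on every vertical curve in $\gamma^{-1}(B)$;
\item $c_1(\ov P)>0$, and some multiple of $\ov P$ has small sections with no common zero on $C$;
\item $\ov P\cdot\gamma^*\ov G_i\le2\eps\,[F:\Q]\deg_CP$ for $0\le i\le m$.
\end{enumerate}
\end{proposition}

\subsection{The choice of the curve}
The coefficients of the equations of the curve will be roots of unity. Write $\Phi_\ell$ for the $\ell$-th cyclotomic polynomial.

\begin{lemma}\label{L:roots}
Let $T$ be a closed subset of $\Af^N_\Z$ or of $\Af^N_\Q$, of dimension at most $N-1$. Choose primes
$\ell_1,\dots,\ell_N$ in turn, each larger than a suitable bound depending on $T$ and on the earlier ones. Then $T$ is
disjoint from $\{\Phi_{\ell_1}(x_1)=\dots=\Phi_{\ell_N}(x_N)=0\}$.
\end{lemma}

\begin{proof}
For distinct primes $\ell$ and $\ell'$, the polynomials $\Phi_\ell$ and $\Phi_{\ell'}$ generate the unit ideal of $\Z[x]$.
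So $\Phi_\ell(x_1)$ vanishes identically on a given component of $T$ for at most one $\ell$. For large $\ell_1$,
intersecting with $\{\Phi_{\ell_1}(x_1)=0\}$ therefore lowers the dimension. Repeat this $N$ times.
\end{proof}

Let $k$ be a large factorial. For parameters $a=(a_{ji})_{j\le d,\,i\le r}$ and $\beta=(\beta_j)_{j<d}$, consider
the sections of $kL_k$ given by
\[
s_j:=\sum_ia_{ji}b_i\quad(1\le j\le d),\qquad s_j':=s_j+\beta_js_d\quad(1\le j<d).
\]
We take the parameters to be roots of unity of distinct large prime orders, chosen in turn, with the $a_{ji}$ first.
For a number field $F$ containing them, define closed subschemes of $\cX_k\otimes O_F$ by
\[
\cZ:=\{s_1=\dots=s_d=0\}\ \subset\ \cC':=\{s_1'=\dots=s_{d-1}'=0\}.
\]
Note that $\cZ$ does not depend on $\beta$. If $d=1$, then $\cC'$ is all of $\cX_k\otimes O_F$.

Let $\partial\subset\cX_k$ be the closure of the preimage of $B_\Q$. Let $V_p^\circ$ be the dense open subset of $V_p$
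consisting of the points that map to $\cU$ and near which $\cX_k\to\PP^d_\Z$ is an isomorphism. By
Lemma~\ref{L:roots} we can arrange the following.
\begin{enumerate}[label=(C\arabic*)]
\item $Z:=\cZ_F$ consists of $k^dL^d$ reduced points. Moreover, $C:=\cC'_F$ is a smooth, geometrically connected curve
that is not contained in $\pi^{-1}(Y)$.
\item Above each $p\in S$, the fibers of $\cZ$ are finite and meet $V_p$ only in $V_p^\circ$, and the fibers of
$\cC'$ have dimension at most one.
\item All fibers of $\cC'\cap\partial$ over $O_F$ are finite.
\end{enumerate}
Indeed, let $N$ be the number of parameters. By Bertini's theorem, (C1) holds outside a proper closed subset of
$\Af^N_\Q$. The $b_i$ have no common zero, so (C2) holds outside proper closed subsets of the spaces $\Af^N_{\F_p}$, $p\in S$.
For the same reason, the closed subset of $\Af^N_\Z$ where (C3) fails contains no fiber.
Its generic fiber has codimension at least two. To see this, intersect $\partial_\Q$ with the $s_j'$ one at a time.
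A failure forces some $s_j'$ to vanish on a positive-dimensional component of the preceding intersection. As $kL$ is very ample
on $X$, this imposes at least two linear conditions on $s_j'$. So this closed subset has dimension at most $N-1$.
\smallskip

We impose one more condition on $\beta$ after $a$ has been chosen. Let $F_1$ be a number field over which $a$ and the points of
$Z$ are defined. From now on $F$ contains $F_1$. Let $\fp$ be a prime of $F_1$ above $p\in S$. Call a point of
$Z$ \emph{bad at $\fp$} if its reduction maps into $B$.

Near $V_p^\circ$, the scheme $\cZ$ is a complete intersection with finite fiber in a smooth scheme, so it is flat.
Hence exactly $k^dL_k^d\cdot V_p$ points of $Z$ reduce into $V_p^\circ$, and none of them is bad. By
Lemma~\ref{L:mass} there are only $o(k^d)$ bad points. Forms of degree $n$ in $d+1$ variables make up a space of dimension
greater than $n^d/d!$. So there are positive integers $n_k$, independent of $a$ and $\fp$, with
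\[
\theta_k:=n_k/k\to0
\]
and the following property. Some form $\phi_\fp$ of degree $n_k$ in the sections $y_0,\dots,y_d$ of
\eqref{E:noether} vanishes at all points that are bad at $\fp$. We scale $\phi_\fp$ so that its coefficients are $\fp$-integral and not all in $\fp$.

The $y_i$ define a finite morphism from the fiber of $\cX$ to $\PP^d$, so each component of that fiber maps onto
$\PP^d$. Therefore
\begin{equation}\label{E:primitive}
\text{$\phi_\fp$ vanishes on no component of the fiber of $\cX\otimes O_{F_1}$ at $\fp$.}
\end{equation}
It may vanish on components of the fiber of $\cX_k$. On $\cX_k\otimes O_{F_1,\fp}$ write
$\dv\phi_\fp=H_\fp+J_\fp$, with $H_\fp$ horizontal and $J_\fp$ vertical. We require:
\begin{enumerate}[label=(C\arabic*),start=4]
\item For each $\fp$ above $S$, the fibers of $H_\fp\cap\cC'$ above $\fp$ are finite.
\end{enumerate}
The special fiber of $H_\fp$ has dimension at most $d-1$. On $\{s_d=0\}$ it meets $\cC'$ inside $\cZ$, hence in a finite
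set. Off $\{s_d=0\}$ it meets $\cC'$ in the fiber over $\beta$ of the map $(-s_j/s_d)_{j<d}$ to $\Af^{d-1}$. That fiber is
finite for $\beta$ outside a proper closed subset. So Lemma~\ref{L:roots} lets us achieve (C4) while choosing $\beta$.

\subsection{The vertical correction}
Let $\cC$ be a desingularization of the closure of $C$ in $\cX_k\otimes O_F$, and let $\gamma:\cC\to\PP^d_\Z$ be the induced
map. Put $\Delta:=\deg_CL=k^{d-1}L^d$. Call a vertical curve of $\cC$ \emph{bad} if $\gamma$ maps it into $B$.

Every fiber has a component that is not bad. Above $S$ this holds because some point of $Z$ is not bad. Above
$p\notin S$, the fiber of $\cX_k$ is irreducible and meets the preimage of $B$ only in $\partial$. By (C3), every bad curve
above such a prime is therefore contracted to a point of $\cX_k$. This proves the claim, and it shows that $L_k$ has
degree zero on these curves.

The intersection form on the components of a fiber is negative semidefinite, with kernel spanned by the whole fiber
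\cite[\S9.1]{Li}. So it is negative definite on the bad components, and there is a unique $\Q$-divisor $W$ supported on
bad curves such that
\[
(L_k+W)\cdot\Gamma=0\quad\text{for every bad curve }\Gamma.
\]
It lies above $S$. It is effective, because $W\cdot\Gamma\le0$ for every bad $\Gamma$. Consequently
\[
\ov P:=\ov L_k+W,
\]
with the metric of $\ov L$, satisfies (P1). It satisfies (P2) because $P-L$ is effective and vertical.

For a prime $\fp$ of $F$ above $p\in S$, let $\langle\cdot,\cdot\rangle_\fp$ be the intersection number on the fiber at
$\fp$, divided by the ramification index. Thus $\langle L,\dv p\rangle_\fp=\Delta$.

\begin{lemma}\label{L:key}
We have $\langle L,W\rangle_\fp=O(\sqrt{\theta_k}\,\Delta)$, with a constant depending only on $d$ and $c_0$.
\end{lemma}

\begin{proof}
We work over $O_{F,\fp}$ and drop the subscript $\fp$. The objects $\phi$, $H$, $J$ are those attached to the prime of $F_1$
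below $\fp$. Put
\[
w:=\langle L_k,W\rangle=-\langle W,W\rangle\ge0.
\]
By \eqref{E:Ek}, $-\langle E_k,E_k\rangle=\langle L,E_k\rangle-\langle L_k,E_k\rangle\le c_0\Delta$. The
Cauchy--Schwarz inequality gives
\begin{equation}\label{E:CS}
\langle L,W\rangle=w-\langle E_k,W\rangle\le w+\sqrt{c_0\Delta w}.
\end{equation}
So it suffices to bound $w$.
\smallskip

\emph{Step 1: the auxiliary form.} The divisor of $s_d$ on $\cC$ is the closure of $Z$ plus a vertical part. By (C2), each
component $\Gamma$ of the vertical part is contracted to a point of $\cX_k$. If $\Gamma$ is bad, then
$\langle W,\Gamma\rangle=-\langle L_k,\Gamma\rangle=0$. Otherwise $\gamma(\Gamma)$ is a point of $\cU$, and $\Gamma$ is
disjoint from $W$. The closures of the points of $Z$ that are not bad are also disjoint from $W$. Hence
$kw=\langle W,Z_{\rm bad}\rangle$, where $Z_{\rm bad}$ is the closure of the set of bad points.

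By (C4), $\phi$ does not vanish identically on $C$. Write its divisor on $\cC$ as $H_C+J_C$, with $H_C$ horizontal and $J_C$
vertical. Then $H_C\ge Z_{\rm bad}$ and $J_C\ge0$. Since $W\ge0$ and $L_k+W$ is relatively nef,
\begin{equation}\label{E:step1}
kw\le\langle W,H_C\rangle=n_k\langle L,W\rangle-\langle W,J_C\rangle
\le n_k\langle L,W\rangle+\langle L_k,J_C\rangle.
\end{equation}

\emph{Step 2: the vertical part.} We claim that
\begin{equation}\label{E:step2}
\langle L_k,J_C\rangle\le d\,c_0\,n_k\Delta.
\end{equation}
By (C2) and (C4), the divisors of $s_1',\dots,s_{d-1}',\phi$ meet properly on $\cX_k\otimes O_{F,\fp}$. Their intersection
cycle does not depend on the order of the factors \cite[\S2.4, \S20.1]{Fu}. Taking $\phi$ last, we obtain the push-forward of
$H_C+J_C$. Taking $\phi$ first, we obtain a cycle on $H$, which is horizontal by (C4), plus a cycle on $J$, which is vertical.
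Comparing the $L_k$-degrees of the vertical parts gives
\[
\langle L_k,J_C\rangle=k^{d-1}L_k^d\cdot J,
\]
where intersection numbers on the fiber are again divided by the ramification index.

By \eqref{E:primitive} and the projection formula, $L^d\cdot J=0$. Put $\Theta:=\sum_{i=0}^{d-1}L_k^iL^{d-1-i}$, so that
$L_k^d-L^d=\Theta\cdot E_k$. We have $\Theta\cdot E_k\cdot H\ge0$, because $L$ and $L_k$ are relatively nef and the
effective divisor $E_k$ contains no component of $H$. Since $H+J$ is the divisor of a section of $n_kL$, \eqref{E:Ek} gives
\[
L_k^d\cdot J=\Theta\cdot E_k\cdot J\le n_k\,\Theta\cdot L\cdot E_k\le n_k\,c_0\,d\,L^d.
\]
This proves \eqref{E:step2}.
\smallskip

\emph{Step 3: conclusion.} By \eqref{E:CS}, $\langle L,W\rangle\le2w+c_0\Delta$. Together with \eqref{E:step1} and
\eqref{E:step2}, this gives $w\le\theta_k\big(2w+(d+1)c_0\Delta\big)$. Once $\theta_k\le1/4$ we obtain
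$w\le2(d+1)c_0\theta_k\Delta$, and \eqref{E:CS} finishes the proof.
\end{proof}

\subsection{Intersection numbers on the curve}

\begin{lemma}\label{L:restrict}
If the orders of the roots of unity are large enough in terms of $k$, then for $0\le i\le m$,
\[
\frac{(\ov L_k\cdot\ov G_i\,|\,\cC)}{[F:\Q]}\le k^{d-1}\,\ov L_k^d\cdot\ov G_i+O(k^{d-2}\log k).
\]
\end{lemma}

\begin{proof}
The constant terms in $\ov G_i$ contribute equally to both sides. So it suffices to treat $\ov B$ and $\ov\cO(\psi)$,
where $\psi$ is one of the $\psi_i$.

For $\ov B$, apply \eqref{E:induction} successively to $s_1',\dots,s_{d-1}'$. Vertical components may be discarded at each
step, because $L_k$ and $B$ are relatively nef. The curvature forms are semipositive, and $\log\Vert s_j'\Vert\le O(\log k)$ by
Lemma~\ref{L:generators}. Hence
\[
\frac{(k\ov L_k\cdot\ov B\,|\,\cC)}{[F:\Q]}\le(k\ov L_k)^d\cdot\ov B+O(k^{d-1}\log k),
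\]
as required.

For $\ov\cO(\psi)$, put $\omega:=c_1(\ov L)$. The left side is the average of $I(a,\beta):=\int_{C_{a,\beta}}\psi\,\omega$ over the
Galois conjugates of $(a,\beta)$, where $C_{a,\beta}\subset X(\C)$ is the curve with these parameters. The function $I$ is bounded
and continuous on the part of the unit torus where $C_{a,\beta}$ is a smooth curve. The rest of the torus is a closed null
set. The orders are distinct primes, so the Galois orbit is a product of full sets of primitive roots of unity. As the orders
grow, the average therefore tends to the Haar integral of $I$.

To compute this integral, fix $\beta$ and $s_d$. Then $s_1',\dots,s_{d-1}'$ are independent random sections. The Mahler
measure of a polynomial of degree one lies between the maximum and the sum of the moduli of its coefficients. So, by
Lemma~\ref{L:generators}, the expectation of $\log\Vert s_j'\Vert$ is $O(\log k)$ uniformly on $X(\C)$. Put
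$X_j:=\{s_1'=\dots=s_j'=0\}$, which is almost surely smooth. With the appropriate normalization of $dd^c$, the
Poincar\'e--Lelong formula reads
\[
\int_{X_j}\psi\,\omega^{d-j}-k\int_{X_{j-1}}\psi\,\omega^{d-j+1}
=\int_{X_{j-1}}\log\Vert s_j'\Vert\,dd^c\psi\wedge\omega^{d-j}.
\]
The form $\pm dd^c\psi$ is bounded by a fixed multiple of $\omega$, so the expectation of the right side is $O(k^{j-1}\log k)$. Multiply by
$k^{d-1-j}$ and sum over $j$. The Haar integral of $I$ is then $k^{d-1}\int\psi\,\omega^d+O(k^{d-2}\log k)$.
\end{proof}

\begin{proof}[The proof of Proposition~\ref{P:curve}]
Only (P3) remains. For $i\ge1$ we have $W\cdot\ov G_i=0$. Fix $\lambda>0$ such that $\lambda L-\pi^*B$ is relatively nef on $\cX$.
Since $W\ge0$, Lemma~\ref{L:key} gives
\[
\frac{W\cdot\ov G_0}{[F:\Q]}\le\lambda\sum_{p\in S}\log p\;\max_{\fp\mid p}\langle L,W\rangle_\fp
=O(\sqrt{\theta_k}\,\Delta).
\]
Combining this with Lemma~\ref{L:restrict} and \eqref{E:ambient}, we find
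\[
\frac{\ov P\cdot\ov G_i}{[F:\Q]\,\Delta}\le\eps+O\Big(\frac{\log k}{k}+\sqrt{\theta_k}\Big).
\]
As $\deg_CP=\Delta$, this is (P3) when $k$ is a large enough factorial.
\end{proof}

\section{Integral points and the proof of Theorem~\ref{T:integral}}\label{S:integral}

The next statement is a case of \cite[Corollary~F]{QY}. To keep the article self-contained we give a short proof, by the
coefficient adjustment method that goes back to Fekete and Szeg\H{o}.

\begin{proposition}\label{P:points}
Let $\cC$, $\gamma$ and $\ov P$ be as in Proposition~\ref{P:curve}. There are closed points $x_n\in C$, of degree tending to
infinity, such that $\gamma(x_n)\in\cU(\ov\Z)$ and
\[
h_{\ov G_i}(\gamma(x_n))\to\frac{\ov P\cdot\gamma^*\ov G_i}{[F:\Q]\deg_CP}\quad(0\le i\le m).
\]
\end{proposition}

\begin{proof}
We replace $\ov P$ by multiples as needed. By Result~\ref{R:semiample}, $P$ is the pull-back of an ample line bundle, also
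written $P$, under a birational morphism $\cC\to\cC^\flat$ to a normal model of $C$. Let $T$ be the image of
$\gamma^{-1}(B)$, with its reduced structure. By (P1), $T$ is finite over $\Z$. Its Picard group is therefore finite, and we may
assume that $P|_T$ has a generator $\sigma$.

By (P2), $\ov P$ has nonnegative height on each horizontal component of $T$. So the product of $\Vert\sigma\Vert$ over the
complex points of such a component is at most $1$. By Dirichlet's unit theorem for the order $\cO(T)$, we can multiply
$\sigma^n$ by a unit to get a generator $\sigma_n$ of $nP|_T$ whose norms on $T(\C)$ are bounded independently of $n$.

Choose a prime $\fq$ of $F$ above which $\cC=\cC^\flat$ is smooth, and let $\mathfrak m$ be the divisor cut out by $T$ on the
fiber $\cC_\fq$. The pair $(nP|_{\cC_\fq},\sigma_n|_{\mathfrak m})$ defines a ray class modulo $\mathfrak m$. By the analogue of
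Dirichlet's theorem for function fields \cite[Chapter~9]{Ro}, every ray class of large degree contains a prime divisor.
So for large $n$, the bundle $nP|_{\cC_\fq}$ has a section that agrees with $\sigma_n$ on $\mathfrak m$ and whose divisor is a
single reduced closed point. These two sections glue on $T\cup\cC_\fq$. By Serre vanishing, the result lifts to a section
$s_n^0\in H^0(\cC^\flat,nP)$.

We may change $s_n^0$ by any element of $H^0(\cC^\flat,nP\otimes I)$, where $I$ is the ideal of $T\cup\cC_\fq$. By
Lemma~\ref{L:basis}, this lattice has a basis of exponentially small sections. Its real span consists of all
conjugation-invariant sections on $\cC(\C)$ that vanish on $T(\C)$.

Let $\Sigma\subset\cC(\C)\setminus T(\C)$ be finite and conjugation-invariant. By Result~\ref{R:bergman}(2) and averaging, there
is an invariant section of $nP$ of sup norm $e^{o(n)}$ that equals $\sigma_n$ on $T(\C)$ and has norm $2$ on $\Sigma$.
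Changing $s_n^0$ by a lattice element, we get an integral section $s_n$ within $o(1)$ of it. Now let $\Sigma=\Sigma_n$ increase
slowly to a dense set. The functions $v_n:=n^{-1}\log\Vert s_n\Vert$ then satisfy
\[
dd^cv_n\ge-c_1(\ov P),\qquad\sup v_n\le o(1),\qquad v_n\ge0\ \text{ on }\Sigma_n.
\]
So they are relatively compact in $L^1$. By Hartogs' lemma, every upper semicontinuous limit is nonpositive everywhere and
nonnegative on a dense set. Hence $v_n\to0$ in $L^1$.

The divisor of $s_n$ on $\cC$ is disjoint from $\gamma^{-1}(B)$, and it meets $\cC_\fq$ in one reduced closed point. Its horizontal
part is therefore the closure of a single closed point $x_n$, of degree $n\deg_CP$ over $F$, and $\gamma(x_n)\in\cU(\ov\Z)$.
The line bundle $G_i$ is trivial on $\cU$, so the vertical components of $\dv s_n$ contribute nothing to
\eqref{E:induction}. That formula becomes
\[
n\,[F:\Q]\deg_CP\cdot h_{\ov G_i}(\gamma(x_n))=n\,\ov P\cdot\gamma^*\ov G_i+n\int v_n\,c_1(\gamma^*\ov G_i),
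\]
and the last integral tends to zero.
\end{proof}

For the converse direction of Theorem~\ref{T:integral} we use a slightly more general lemma. Write $h_{\ov B}(Z)$ for the average of
$h_{\ov B}$ over $Z$.

\begin{lemma}\label{L:necessary}
Let $Z_n\subset\cU(\ov\Q)$ be a generic sequence with $\delta_{Z_n}\to\mu$ weak* and
$h_{\ov B}(Z_n)\to\int g\,d\mu<\infty$. Then $\int\log|f|\,d\mu\ge0$ for every nonzero $f\in R$.
\end{lemma}

\begin{proof}
View $f$ as a section of $lB$ for some $l\ge1$, so that $lg-\log|f|$ is bounded below. For $M>0$, the function
$\chi:=\min(lg-\log|f|,M)$ is bounded and continuous on $\cU(\C)$. If $f(x)\ne0$, computing the height with the section $f$ gives
$l\,h_{\ov B}(x)\ge\int\chi\,d\delta_x$. For the other points we use $h_{\ov B}\ge0$. Thus
\[
l\,h_{\ov B}(Z_n)\ge\int\chi\,d\delta_{Z_n}-M\,\delta_{Z_n}(\{f=0\}).
\]
Let $n\to\infty$, and then let $M\to\infty$.
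\end{proof}

\begin{proof}[The proof of Theorem~\ref{T:integral}]
Lemma~\ref{L:necessary} shows that (ii) implies (i). Assume (i). Since $\gamma^{-1}(Y)\cap C$ is finite,
Propositions~\ref{P:curve} and~\ref{P:points} give a point as in \eqref{E:goal}. Choose a sequence $\psi_1,\psi_2,\dots$ of smooth
invariant functions that is dense among the continuous invariant functions on $\PP^d(\C)$. Enumerate the hypersurfaces defined over
$\Q$. Applying \eqref{E:goal} with $\eps=1/n$, we find $x_n\in\cU(\ov\Z)$ outside the first $n$ hypersurfaces such that
\[
\int\xi\,d\delta_{x_n}\le\int\xi\,d\mu+\frac4n\quad\text{for }\xi=g,\pm\psi_1,\dots,\pm\psi_n.
\]
This sequence is generic. The measures $\delta_{x_n}$ and $\mu$ are invariant under conjugation, so $\delta_{x_n}\to\mu$ on
$\PP^d(\C)$. As $\mu(\cU(\C))=1$, they also converge weak* on $\cU(\C)$. Finally, $g$ is continuous and positive, so
$\liminf\int g\,d\delta_{x_n}\ge\int g\,d\mu$. This proves (ii).
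\end{proof}

\section{Proof of Theorem~\ref{T:units}}\label{S:units}

We now take $Q=z_1\cdots z_d$. Then $R=\Z[z_1^{\pm1},\dots,z_d^{\pm1}]$, and $\cU(\ov\Z)$ is the set of unit points.

\begin{proof}[The proof of Theorem~\ref{T:units}]
Both $g$ and $1+\rho_K$ are comparable to $1+\max_i|\log|z_i||$. Let $0\le\chi\le1$ be a continuous function with compact support
that equals $1$ near $K$. Then $(1-\chi)g$ and $(1-\chi)\rho_K$ are bounded by constant multiples of each other. So if
$\delta_{Z_n}\to\mu$ and $\mu$ is supported on $K$, then
\begin{equation}\label{E:moments}
\int\rho_K\,d\delta_{Z_n}\to0\quad\Longleftrightarrow\quad\int g\,d\delta_{Z_n}\to\int g\,d\mu.
\end{equation}

Assume (c). Theorem~\ref{T:integral} and \eqref{E:moments} give (b), and (b) clearly implies (a).
Assume (a). Then $\mu$ is invariant under conjugation and supported on $K$. The non-archimedean part of $h_{\ov B}(Z_n)$ is the
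average over $x\in Z_n$ of
\[
\sum_p\log\frac{\max(1,|x_1|_p,\dots,|x_d|_p)^{d+1}}{|x_1\cdots x_d|_p}.
\]
This average lies between $0$ and $(d+2)h_K(Z_n)$. By \eqref{E:moments} and Lemma~\ref{L:necessary}, (c) holds.

Finally, $\rho_K$ is proper, so $\{\delta_{Z_n}\}$ is tight whenever $h_K(Z_n)\to0$. Every subsequence then has a further
subsequence that converges to a probability measure, and the last assertion follows.
\end{proof}

\begin{proof}[The proof of Corollary~\ref{C:FS}]
By Theorem~\ref{T:units}, (2) says that $\int\psi\,d\mu\le0$ for some $\mu\in\cA(K)$. This is incompatible with (1).

Suppose that (2) fails. Averaging a measure with its conjugate preserves all the integrals involved. So no probability measure on
$K$ gives a nonnegative integral to $-\psi$ and to all the functions $\max(\log|f|,-M)$, with $0\ne f\in R$ and $M>0$. By compactness,
this is already so for $-\psi$ and finitely many of them, say $\max(\log|f_i|,-M_i)$. The possible vectors of integrals form a
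compact convex set that misses the nonnegative orthant. Separating the two sets, we find $a_i\ge0$ with
\[
-a_0\psi+\sum_{i\ge1}a_i\max(\log|f_i|,-M_i)<0\quad\text{on }K.
\]
After a small perturbation and a rescaling, the $a_i$ are positive integers. Then (1) holds with $m=a_0$ and $f=\prod f_i^{a_i}$.
\end{proof}

\subsection{The theorem of Levenberg and Londhe}\label{SS:LL}
Let $K\subset\C^*$ be compact and nonpolar. Let $g_0$ and $g_\infty$ be its Green's functions with poles at $0$ and $\infty$, and let
$\nu^0$ and $\nu^\infty$ be the corresponding harmonic measures. In \cite{LL}, the measure $\nu_K=s_1\nu^0+s_2\nu^\infty$ of a set of
Cantor capacity one is defined by numbers $s_1,s_2\ge0$ with $s_1+s_2=1$ and
\begin{equation}\label{E:cantor}
\begin{aligned}
s_1\lim_{z\to0}\big(g_0(z)+\log|z|\big)+s_2\,g_\infty(0)&=0,\\
s_1\,g_0(\infty)+s_2\lim_{z\to\infty}\big(g_\infty(z)-\log|z|\big)&=0.
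\end{aligned}
\end{equation}
Let $K'$ be the complement, in the Riemann sphere, of the components of the complement of $K$ that contain $0$ or $\infty$.

The height of $p=a_nz^n+\dots+a_0$ in \cite{LL} is $n^{-1}\log|a_0a_n|$ plus the average of $g_0+g_\infty$ over the zeros of $p$.
The first term is at least the non-archimedean part of $h_{K'}$ on the zero set. For each $\eta>0$ there is a constant $c_\eta$ with
$\rho_{K'}\le\eta+c_\eta(g_0+g_\infty)$. So the zero sets in \cite[Theorem~1.1]{LL} form a generic sequence with $h_{K'}\to0$. That
theorem thus follows from Theorem~\ref{T:units} and the next statement.

\begin{proposition}
If \eqref{E:cantor} holds, then $\cA(K')\subset\{\nu_K\}$.
\end{proposition}

\begin{proof}
Let $I$ denote logarithmic energy. The function $v:=s_1g_0+s_2g_\infty+s_1\log|z|$ is subharmonic on $\C$ with Riesz measure
$\nu_K$. The second equation in \eqref{E:cantor} gives $v(z)=\int\log|z-w|\,d\nu_K(w)$. The first gives
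$\int\log|w|\,d\nu_K(w)=v(0)=0$. Since $v=s_1\log|z|$ quasi-everywhere on $K'$, we get $I(\nu_K)=0$.

Let $\mu\in\cA(K')$. Taking $f=z^{\pm1}$ in \eqref{E:smyth} gives $\int\log|z|\,d\mu=0$. By Theorem~\ref{T:units}, $\mu$ is the
limit of the conjugates of units $x_n$ of growing degree with $h_{K'}(x_n)\to0$. Their discriminants are nonzero integers, so
\[
\iint\max(\log|z-w|,-M)\,d\delta_{x_n}(z)\,d\delta_{x_n}(w)\ge-\frac{M}{\deg x_n}.
\]
The integrand is $O(g(z)+g(w))$, so \eqref{E:moments} allows us to let $n\to\infty$. Letting $M\to\infty$ then gives
$I(\mu)\le0$. In particular $\mu$ does not charge polar sets, and so $\int v\,d\mu=0$. Hence
\[
I(\mu-\nu_K)=I(\mu)+2\int v\,d\mu+I(\nu_K)\le0,
\]
which forces $\mu=\nu_K$ by \cite[Lemma~I.1.8]{ST}.
\end{proof}

\end{document}
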